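\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\MI}{\mathbf{I}}
\newcommand{\e}{\epsilon}
\newcommand{\mc}{\mathcal}

\title{Sums and Intersections of Nonlinear Cantor Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that if two real analytic Cantor sets are non-resonant and their dimensions add to more than $1$, then the convolution of their Hausdorff measures has a H\"older continuous density. In particular their sum contains an interval. We also prove Furstenberg's intersection bound for all non-resonant pairs. Non-resonance is an explicit condition which fails only in infinite codimension. As an application, for all $c,c'<-2$ the sum of the Julia sets of $z^2+c$ and $z^2+c'$ contains an interval whenever their dimensions add to more than $1$.
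\end{abstract}

\maketitle

\section{Introduction}

Let $I_1\subset\R$ be a compact interval. We consider a finite system of at least two real analytic maps $g_i:I_1\to I_1$ with nonvanishing derivatives and disjoint images. For a word $w=w_1\cdots w_n$ we write $g_w=g_{w_1}\circ\cdots\circ g_{w_n}$, and we assume that $|g_w'|\le C\lambda^n$ for some $\lambda<1$. The attractor $K_1$ is a Cantor set of dimension $d_1\in(0,1)$. We let $\mu_1$ be the $d_1$-dimensional Hausdorff measure on it. A second system $h_j:I_2\to I_2$ of the same kind gives $K_2,d_2,\mu_2$. We put $d=d_1+d_2$.

If $d<1$, then $K_1+K_2$ has measure zero. The question whether it contains an interval when $d>1$ goes back to Palis's work on homoclinic bifurcations \cite{PT}. We answer it under a condition on the limit geometries of the two sets \cite{Su,MY}, which are defined as follows. Fix $x_*\in K_1$ and $y_*\in K_2$, and let
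$$A_w=\frac{g_w-g_w(x_*)}{g_w'(x_*)},\qquad B_v=\frac{h_v-h_v(y_*)}{h_v'(y_*)}.$$
For a left-infinite word $\theta=\cdots\theta_2\theta_1$, the maps $A_{\theta_n\cdots\theta_1}$ converge to an analytic coordinate $A_\theta$ on $I_1$. In the same way we get coordinates $B_\eta$ on $I_2$.

\begin{definition}
Let $\phi$ be a real analytic germ at $x\in K_1$ with $\phi(x)\in K_2$ and $\phi'(x)\ne0$. It is \emph{straight} for $(\theta,\eta)$ if $B_\eta\circ\phi\circ A_\theta^{-1}$ is affine. The two systems are \emph{resonant} if some germ is straight for two different pairs $(\theta,\eta)$.
\end{definition}

\begin{theorem}\label{main}
Suppose the two systems are not resonant.
\begin{enumerate}
\item[(a)] For every $t\in\R$, the set $K_1\cap(t-K_2)$ has upper box dimension at most $\max\{0,d-1\}$.
\item[(b)] If $d>1$, then $\mu_1*\mu_2$ has a H\"older continuous density. In particular $K_1+K_2$ is the closure of its interior.
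\end{enumerate}
\end{theorem}

Conjugating either system by an analytic diffeomorphism does not affect resonance. So the theorem also applies to $u_1(K_1)$ and $u_2(K_2)$ for all analytic diffeomorphisms $u_i$ defined on $I_i$. Resonant pairs have infinite codimension, in the sense of Proposition \ref{codim}.

For $c<-2$, let $\mc J_c\subset\R$ be the Julia set of $z^2+c$ and let $\delta(c)$ be its dimension.

\begin{corollary}\label{julia}
Suppose $c,c'<-2$ and $\delta(c)+\delta(c')>1$. Then $\mc J_c+s\mc J_{c'}$ is the closure of its interior for every real $s\ne0$.
\end{corollary}

According to the numerical plot in \cite{Fu}, this covers all $c,c'\in(-4.6,-2)$.

Moreira and Yoccoz \cite{MY} proved that the sum contains an interval for an open and dense set of smooth pairs with $d>1$. Their proof perturbs the pair at random, and does not tell whether a given pair belongs to that set. For a given pair, the classical criterion is Newhouse's thickness condition (see \cite{PT}), which is much stronger than $d>1$. Under mild explicit hypotheses the sum is known to have dimension $\min\{1,d\}$ \cite{HS,Mo}, and absolute continuity is known for almost every parameter in suitable families \cite{DGS}. See \cite{ACM} for a recent survey. Part (b) gives intervals and a continuous density throughout the range $d>1$, with no perturbation and no exceptional parameters. Part (a) is a nonlinear form of Furstenberg's intersection conjecture \cite{Fur}, whose original form was proved by Shmerkin \cite{Sh} and Wu \cite{Wu1}.

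Some hypothesis is needed: if $K_2=-K_1$, then the bound in (a) fails at $t=0$ and $\mu_1*\mu_2$ has no bounded density. A pair is resonant when one system is affine or when both consist of M\"obius maps. We do not prove the existence of intervals in those cases.

Our starting point is the key idea of Fu \cite{Fu}: the derivatives of the phases $\log|g_w'|$ of different words are separated, by an amount that depends on where the words first differ. Fu combines this with a stopping time partition and integration by parts to obtain a zero-free region for a dynamical zeta function. We use a separation of the same kind to recover two words from the jet of one curve. It forces the magnified pieces of a line $x+y=t$ to cross each other, and an entropy argument turns these crossings into a spreading of their positions.

We prove the separation in Section \ref{prop} and count rectangles along a line in Section \ref{rect}. Section \ref{priori} contains an a priori bound in $L^1$, and Section \ref{entropy} two entropy lemmas. Theorem \ref{main} is proved in Section \ref{proof}. In Section \ref{examples} we check non-resonance in examples and prove Corollary \ref{julia}.

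\medbreak
\noindent{\bf Notation.}
We write $a\lesssim b$ or $a=O(b)$ for $|a|\le Cb$, where $C$ may depend on the two systems, and $a\sim b$ for $a\lesssim b\lesssim a$. We let $[x]_j=2^{-j}\lfloor2^jx\rfloor$. For a polynomial $q$, we obtain $[q]_j$ by rounding each coefficient in this way, and $\|q\|$ is the largest absolute value of a coefficient.

Logarithms are in base $2$. We write $H$ for Shannon entropy and $\MI$ for mutual information. A random variable \emph{nearly determines} another if it determines it up to $O(1)$ choices. Replacing a variable by one that nearly determines it, and is nearly determined by it, changes these quantities by $O(1)$.

We fix an even $\varphi\in C_c^\infty(-1,1)$ with integral $1$, and put $\psi(u)=2\varphi(2u)-\varphi(u)$ and $\psi_r(u)=r^{-1}\psi(u/r)$. Every finite measure $\nu$ satisfies, in the sense of distributions,
\begin{equation}\label{LP}
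\nu=\nu*\varphi+\sum_{j\ge0}\nu*\psi_{2^{-j}}.
\end{equation}

\section{Properties of the Two Systems}\label{prop}

We recall some standard consequences of bounded distortion (see \cite{PT,MY}), stated for the first system. Let $r_w=|g_w(I_1)|/|I_1|$. Then $|g_w'|\sim r_w$, $r_{uw}\sim r_ur_w$ and $C^{-|w|}\le r_w\lesssim\lambda^{|w|}$. The maps $A_w$ are holomorphic on a fixed complex neighborhood of $I_1$, on which
\begin{equation}\label{dist}
|A_w'|\sim1,\qquad |A_{uw}-A_w|\lesssim r_w.
\end{equation}
The coordinate $A_{\theta w}$ is an affine function of $A_\theta\circ g_w$. A ball of radius $r\le1$ centered on $K_1$ has $\mu_1$-measure $\sim r^{d_1}$, and $\sum_{|w|=m}r_w^{d_1}\sim1$.

A word $w$ has \emph{level} $n\ge0$ if $r_w\le2^{-n}$ and no proper prefix of $w$ has this property. A \emph{rectangle} of level $n$ is a pair $R=(w,v)$ of words of level $n$, one from each system. We identify it with $g_w(K_1)\times h_v(K_2)$. The rectangles of level $n$ partition $K_1\times K_2$. There are $\sim2^{dn}$ of them, they have diameter $\sim2^{-n}$, and they are $\gtrsim2^{-n}$ apart.

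We define the \emph{slope}, \emph{shape} and \emph{offset} of $R$ by
$$s_R=\frac{g_w'(x_*)}{h_v'(y_*)},\qquad F_R(x,y)=s_RA_w(x)+B_v(y),\qquad T_R(t)=\frac{t-g_w(x_*)-h_v(y_*)}{h_v'(y_*)}.$$
Then $|s_R|\sim1$ and
\begin{equation}\label{zoom}
g_w(x)+h_v(y)-t=h_v'(y_*)\big(F_R(x,y)-T_R(t)\big).
\end{equation}
So the line $x+y=t$, seen inside $R$, is the curve $F_R=T_R(t)$. We fix $C_0$ such that $|F_R|\le C_0-1$ on $I_1\times I_2$ for all $R$.

The next proposition takes the place of the phase separation in \cite[Section 2]{Fu}. Passing from a qualitative condition to finitely many derivatives by compactness is also a step in \cite{RenShen}.

\begin{proposition}\label{sep}
Suppose the systems are not resonant. There are integers $J_0,C_1$ with the following property. Let $R=(w,v)$ and $\tilde R=(\tilde w,\tilde v)$ have level $n$, and let $(x,y)\in K_1\times K_2$. Write the level curves of $F_R$ and $F_{\tilde R}$ through $(x,y)$ as graphs of germs $\phi$ and $\tilde\phi$. If $1\le k\le n/C_1$ and
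$$|\phi^{(j)}(x)-\tilde\phi^{(j)}(x)|\le2^{-C_1k}\qquad\text{for }1\le j\le J_0,$$
then $w,\tilde w$ have the same last $k$ letters, and so do $v,\tilde v$.
\end{proposition}

\begin{proof}
The germs make sense for any pairs of words, and $|\phi'(x)|\sim r_w/r_v$. We claim that for each $C$ there is $J_0$ such that the last letters agree whenever all four words have length at least $J_0$, $C^{-1}\le r_w/r_v\le C$, and the derivatives of order at most $J_0$ differ by at most $1/J_0$.

If not, take a counterexample for each $J_0$. Along a subsequence, the points and the first derivatives converge, and the words converge to left-infinite words with $(\theta,\eta)\ne(\tilde\theta,\tilde\eta)$. By \eqref{dist} the germs converge with all derivatives. The limits are analytic and have the same Taylor series, so they coincide. This germ is straight for both pairs, which is a contradiction.

We now delete letters one at a time. If $r_w\le r_v$, we delete the common last letter $i$ of $w$ and $\tilde w$. This replaces $x$ by $g_i(x)$ and the germs by $\phi\circ g_i^{-1}$ and $\tilde\phi\circ g_i^{-1}$. Otherwise we delete the common last letter $j$ of $v$ and $\tilde v$, which replaces the germs by $h_j\circ\phi$ and $h_j\circ\tilde\phi$.

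This rule keeps $r_w/r_v$ in a fixed compact subset of $(0,\infty)$, and we choose $C$ accordingly. The jets therefore stay bounded, and each step multiplies the distance between them by at most a constant. Since $r_w\sim r_v$ throughout, both words have lost $k$ letters after $O(k)$ steps. If $C_1$ is large, the claim applies at each of these steps.
\end{proof}

\section{Rectangles Along a Line}\label{rect}

We say that $t$ \emph{crosses} $R=(w,v)$ if $t\in g_w(I_1)+h_v(I_2)$. Let $m(k)$ be the largest number of rectangles of level $n+k$ that lie in one rectangle of level $n$ and are crossed by one $t$, where $n$ and $t$ are arbitrary. Then $1\le m(k+k')\le m(k)m(k')$. Hence
$$\gamma=\lim_{k\to\infty}\frac{\log m(k)}k$$
exists and $m(k)\ge2^{\gamma k}$. Averaging over $t$ gives $\gamma\ge\max\{0,d-1\}$. We put $M(k)=\max_{i\le k}m(i)$, so that $\log M(k)=\gamma k+o(k)$.

\begin{lemma}\label{count}
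Let $R$ be a rectangle, $T\in\R$, $0\le j\le j'$, and let $\Delta$ be an interval of length $2^{-j}$. Then the set
$$\{(x,y)\in K_1\times K_2:\ x\in\Delta,\ |F_R(x,y)-T|\le C2^{-j'}\}$$
meets $O_C(M(j'-j))$ dyadic squares of side $2^{-j'}$.
\end{lemma}

\begin{proof}
Let $R=(w,v)$ have level $n$. The image of the set under $g_w\times h_v$ has diameter $O_C(2^{-n-j})$, so it meets $O_C(1)$ rectangles of level $n+j$. By \eqref{zoom}, it lies within $O_C(2^{-n-j'})$ of a line $x+y=t$. Each rectangle of level $n+j'$ that it meets is therefore crossed by one of $O_C(1)$ fixed numbers. Now use the definition of $m$.
\end{proof}

Both parts of Theorem \ref{main} will follow from the next statement. It says that a nearly maximal family of rectangles along a line has offsets spread over a set of dimension nearly $1$, even after the shape is fixed.

\begin{proposition}\label{spread}
Suppose the systems are not resonant and $\gamma>0$. For every $\sigma\in(0,1)$ there are $\beta,\e\in(0,1)$ such that the following holds for all large $N$, with $\ell=\lfloor\beta N\rfloor$.

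Let $t\in\R$ and $n\ge0$. Let $\Omega$ be a family of at least $2^{(\gamma-\e)N}$ rectangles of level $n+N$, all contained in one rectangle of level $n$ and satisfying $|T_R(t)|\le C_0$. Then there is $\Omega'\subset\Omega$ such that
$$\|F_R-F_{R'}\|_{C^1}\le2^{-3\ell}\quad\text{for }R,R'\in\Omega',\qquad\#\{[T_R(t)]_\ell:R\in\Omega'\}\ge2^{(1-\sigma)\ell}.$$
\end{proposition}

\section{A Priori Bounds}\label{priori}

For $R=(w,v)$, let $\nu_R$ be the image of $|A_w'|^{d_1}\mu_1\times|B_v'|^{d_2}\mu_2$ under $F_R$. By \eqref{zoom}, if $R$ has level $n$, then the image of $(\mu_1\times\mu_2)|_R$ under $x+y$ is an affine copy of $\nu_R$. It is scaled by $h_v'(y_*)$ and multiplied by a weight $\sim2^{-dn}$.

\begin{proposition}\label{L1}
Suppose $d>1$ and the coordinates $A_\theta$ are not all equal. There is $\kappa\in(0,1)$ such that every $\nu_R$ has a density $p_R$, and
$$\|p_R(\cdot+u)-p_R\|_{L^1}\lesssim|u|^\kappa$$
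uniformly in $R$ and $u$.
\end{proposition}

The hypothesis on $A_\theta$ holds for non-resonant systems. The proof applies Marstrand's averaging argument to the slopes of small rectangles, as in \cite{HS,Mo}. We make it quantitative with Naud's version of Dolgopyat's estimate. Let $\mc L_zu=\sum_i|g_i'|^z\,u\circ g_i$, acting on $C^1(\bigcup_ig_i(I_1))$.

\begin{theorem}[{\cite[Theorem 2.3]{Naud}}]\label{naud}
Suppose $A_\theta''/A_\theta'\ne A_{\tilde\theta}''/A_{\tilde\theta}'$ at some point of $K_1$, for some $\theta,\tilde\theta$. Then there are $b_0>0$ and $\lambda_1<1$ such that $\|\mc L^m_{d_1+ib}\|_{C^1\to C^1}\lesssim|b|^2\lambda_1^m$ for all real $b$ with $|b|\ge b_0$ and all $m\ge1$.
\end{theorem}

The assumption is Naud's non-local integrability condition for the logarithm of the derivative. By analyticity it holds as soon as the $A_\theta$ are not all equal.

\begin{proof}[Proof of Proposition \ref{L1}]
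Fix $R=(w^0,v^0)$, of level $n_0$. Let $x\in K_1$, and let $\Delta$ be an interval of length $2^{-5\ell}$. Majorize $1_\Delta$ by a multiple of a Fej\'er kernel with frequencies $O(2^{5\ell})$. We apply Theorem \ref{naud} to $|A'_{w^0}|^{ib}$ when $|b|\ge b_0$, and the trivial bound otherwise. This gives
\begin{equation}\label{slopes}
\sum_{|u|=m}|g_u'(x)|^{d_1}\,1_\Delta\big(\log|(A_{w^0}\circ g_u)'(x)|\big)\lesssim2^{-5\ell}(1+2^{20\ell}\lambda_1^m)\lesssim2^{-5\ell}
\end{equation}
when $m$ is at least a large constant times $\ell$.

Let $n=C\ell$ with $C$ a large integer, and consider the rectangles $R'=(w,v)\subset R$ of level $n_0+n$. Let $\mu_{1,w}$ and $\mu_{2,v}$ be the Hausdorff measures on $A_w(K_1)$ and $B_v(K_2)$. Then $\hat\nu_{R'}(\xi)=\hat\mu_{1,w}(s_{R'}\xi)\hat\mu_{2,v}(\xi)$. The bounds on the measures of balls give, for $\Lambda\ge1$,
\begin{equation}\label{frost}
\int_{-\Lambda}^\Lambda|\hat\mu_{1,w}|^2\lesssim\Lambda^{1-d_1},\qquad\int_{-\Lambda}^\Lambda|\hat\mu_{2,v}|^2\lesssim\Lambda^{1-d_2}.
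\end{equation}

Fix $v$ and $|\xi|\le2^{2\ell}$. Write $w=w^0uu'$, where $u'$ has a fixed length $O(\ell)$ chosen so that $r_{u'}\le2^{-5\ell}$. By \eqref{dist}, replacing $\mu_{1,w}$ by $\mu_{1,u'}$ and moving $s_{R'}$ by $O(2^{-5\ell})$ changes $\hat\mu_{1,w}(s_{R'}\xi)$ by $O(2^{-3\ell})$. There are $O(n)$ possible lengths of $u$. If $C$ is large, \eqref{slopes} applies to each of them, with $x=g_{u'}(x_*)$. Hence
$$2^{-d_1n}\sum_w|\hat\mu_{1,w}(s_{R'}\xi)|^2\lesssim n\sum_{u'}r_{u'}^{d_1}\Big(\int_{|s|\sim1}|\hat\mu_{1,u'}(s\xi)|^2\,ds+2^{-3\ell}\Big)\lesssim n(1+|\xi|)^{-d_1}.$$

For $r\sim2^{-\ell}$ we have $|\hat\psi(r\xi)|^2\lesssim W(\xi):=\min\{|2^{-\ell}\xi|^2,|2^{-\ell}\xi|^{-4}\}$. Let $j=n+\ell+O(1)$. We split $\nu_R$ according to the rectangles $R'$, and use the Cauchy--Schwarz inequality, Plancherel's theorem and \eqref{frost}:
$$\|\nu_R*\psi_{2^{-j}}\|_{L^1}^2\lesssim2^{-dn}\sum_{R'}\int|\hat\nu_{R'}|^2W\lesssim n\sum_{i\ge0}2^{-(d-1)i}W(2^i)+2^{-2\ell}\lesssim n2^{-(d-1)\ell}.$$
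So $\|\nu_R*\psi_{2^{-j}}\|_{L^1}\lesssim2^{-2\kappa j}$ for all $j$, with some $\kappa\in(0,1/2)$. The derivative of this function has $L^1$ norm $O(2^j)$. The result follows from \eqref{LP}, because $\sum_j\min\{2^{-2\kappa j},2^j|u|\}\lesssim|u|^\kappa$.
\end{proof}

\section{Entropy Estimates}\label{entropy}

In this section $\gamma>0$ and a constant $C_*\ge1$ is fixed. We call a set in $2^{-\ell}\Z$ \emph{thin} if, for all $0\le j\le j'\le\ell$, its intersection with any interval of length $2^{-j}$ meets at most $C_*M(j'-j)$ dyadic intervals of length $2^{-j'}$. The random variables in the statements take finitely many values.

The first lemma is a version, for almost independent summands, of the growth of entropy under convolution due to Hochman \cite{Ho}; see also \cite{Sh,RoSh}. We prove it directly. As in \cite{Va}, we measure entropy at a given scale by adding noise.

\begin{lemma}\label{sum}
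For every $\sigma\in(0,1)$ there is $\e>0$ such that the following holds for large $\ell$. Let $\tau,Z$ be real random variables, with $Z$ taking values in a thin set, and let $0\le j_1\le\ell$. Suppose
$$H(Z\mid[Z]_{j_1})\ge\gamma(\ell-j_1)-\e\ell,\qquad\MI(Z;\tau)+\MI(Z;\tau+Z)\le\e\ell.$$
Then $H(\tau+Z)\ge\ell-j_1-\sigma\ell$.
\end{lemma}

\begin{proof}
Let $G$ be a standard Gaussian independent of all other variables. For a finitely valued $S$, de Bruijn's identity \cite{St} can be written as
\begin{equation}\label{bruijn}
\frac d{ds}\MI(S;S+2^{-s}G)=1-\E\big(\E[G\mid S+2^{-s}G]^2\big).
\end{equation}
Put $V=\tau+2^{-s}G$ and
$$\rho(V)=\E[G\mid V],\qquad\tilde\rho(V+Z)=\E[G\mid V+Z],\qquad\bar\rho=\E[G\mid V,Z].$$
Since $\MI(Z;V)=\MI(\tau;V)-\MI(\tau;V\mid Z)$, the identity shows that $\frac d{ds}\MI(Z;V)=\E(\bar\rho-\rho(V))^2$. Likewise $\frac d{ds}\MI(Z;V+Z)=\E(\bar\rho-\tilde\rho(V+Z))^2$. Therefore $e(s)=\|\rho(V)-\tilde\rho(V+Z)\|_{L^2}$ satisfies
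\begin{equation}\label{es}
\int_0^\ell e(s)^2\,ds\le2\e\ell.
\end{equation}

Let $n_1,n_2$ be large integers. For $j_1\le j\le\ell-n_2$, let $Z^*$ be a conditionally independent copy of $Z$ given $(\tau,[Z]_j)$. Let $\mc G_j$ be the event $|Z^*-Z|\ge2^{-j-n_2}$. Outside this event, $Z$ leaves at most three choices for $[Z^*]_{j+n_2}$. By thinness,
$$H([Z]_{j+n_2}\mid\tau,[Z]_j)=H([Z^*]_{j+n_2}\mid\tau,Z)\le3+\PP(\mc G_j)\log(C_*M(n_2)).$$
The sum of the left side over $j$ is at least
$$n_2H(Z\mid\tau,[Z]_{j_1})-O(n_2^2)\ge n_2\big(\gamma(\ell-j_1)-2\e\ell\big)-O(n_2^2).$$
Recall that $\log(C_*M(n_2))=\gamma n_2+o(n_2)$. Given $n_1$, we can therefore choose $n_2$ so that, for small $\e$ and large $\ell$,
\begin{equation}\label{branch}
\sum_j\PP(\mc G_j^c)\le2^{-2n_1}\ell.
\end{equation}

Fix $s\in[j_1,\ell-n_1-n_2-1]$ and take $j=\lceil s\rceil+n_1$. Put $a=2^s(Z^*-Z)$ and $\Phi(u)=\tilde\rho(\tau+Z+2^{-s}u)$. Then $|a|\le2^{-n_1}$, and $|a|\ge2^{-n_1-n_2-1}$ on $\mc G_j$. Since $(V,Z^*)$ has the same law as $(V,Z)$,
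$$\|\Phi(G+a)-\Phi(G)\|_{L^2}\le2e(s),\qquad\|\Phi(G)\|_{L^2}\le1.$$
Translating the Gaussian variable gives
$$\E\Big[1_{\mc G_j}\frac{\Phi(G+a)-\Phi(G)}a\Big]=\E\Big[1_{\mc G_j}\Phi(G)\frac{\exp(aG-a^2/2)-1}a\Big].$$
For fixed $0<|a|\le1$, the last fraction is within $|a|$ of $G$ in $L^2$. Hence
$$\E\,\tilde\rho(V+Z)^2=\E[G\,\Phi(G)]\le\PP(\mc G_j^c)^{1/2}+2^{-n_1}+2^{n_1+n_2+2}e(s).$$
The left side is at most $1$ for every $s$. So by \eqref{es} and \eqref{branch}, its integral over $[j_1,\ell]$ is at most
$$\big(2^{1-n_1}+2^{n_1+n_2+3}\sqrt\e\big)\ell+n_1+n_2+1.$$
This is at most $\sigma\ell$ if we choose $n_1,n_2,\e,\ell$ in this order. Integrating \eqref{bruijn} with $S=\tau+Z$ finishes the proof.
\end{proof}

The second lemma concerns a random curve $\tau+q(\cdot)$ and a random point on it. The mechanism is that two nearby curves which are not parallel produce small vertical translations. Related mechanisms appear in the high entropy method \cite{EK} and in the projection theorems of Orponen \cite{Or} and Wu \cite{Wu2}.

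\begin{lemma}\label{shear}
For every integer $J\ge1$ and all $\sigma,c_*\in(0,1)$ there is $\e>0$ such that the following holds for large $\ell$ and integers $\ell_1\in[\sigma\ell/200,\sigma\ell/100]$.

Let $\tau+q$ be a random polynomial of degree at most $J$, with constant term $\tau$ and coefficients in $2^{-\ell}\Z\cap[0,1)$. Let $X$ be a random variable, and let $\xi$ be a function of $X$ with values in a thin subset of $[0,1)$. Put $U=\tau+[q(\xi)]_\ell$. Suppose
$$\MI(X;\tau,q)\le\e\ell,\qquad\MI(U;q\mid X)\le\e\ell,\qquad H(\xi)\ge(\gamma-\e)\ell,\qquad H([q]_{\ell_1})\ge c_*\ell_1.$$
Then there is a value of $X$ given which $U$ takes at least $2^{(1-\sigma)\ell}$ values.
\end{lemma}

\begin{proof}
Implied constants may depend on $J,\sigma,c_*,C_*$, and we absorb terms $o(\ell)$ into $O(\e\ell)$.

Let $(\tilde\tau,\tilde q)$ be a conditionally independent copy of $(\tau,q)$ given $(X,U)$. Put $\mathbf q=(q,\tilde q)$ and $P=q-\tilde q$. Then
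$$\tilde\tau=\tau+Z,\qquad Z=[q(\xi)]_\ell-[\tilde q(\xi)]_\ell=P(\xi)+O(2^{-\ell}).$$
We have $\MI(X,\tau,q;\tilde q)=\MI(X,U;q)\le2\e\ell$. By the chain rule and symmetry,
\begin{equation}\label{double}
\MI(X;\tau,\mathbf q)=\MI(X;\tilde\tau,\mathbf q)\le3\e\ell,\qquad\MI(q;\tilde q)\le2\e\ell.
\end{equation}
In particular
$$c_*\ell_1-2\e\ell\le H([\tilde q]_{\ell_1}\mid q)\le J\ell_1\,\PP(\|P\|\ge2^{-\ell_1})+O(1).$$
So $\|P\|\ge2^{-\ell_1}$ with probability at least $c_*/(2J)$.

Let $j_0=\lceil\sigma\ell/10\rceil$. Suppose $\|P\|\ge2^{-\ell_1}$. Since $P(0)=0$, the Remez inequality shows that $\{u\in[0,1]:|P'(u)|\le2^{-j_0/2}\}$ is covered by $O(1)$ intervals of length $2^{-\sigma\ell/(25J)}$. By thinness, this set contains at most $2^{\gamma\ell(1-\sigma/(25J))+o(\ell)}$ values of $\xi$. On the other hand, $\xi$ has at most $2^{\gamma\ell+o(\ell)}$ values in all, and $H(\xi\mid\mathbf q)\ge(\gamma-4\e)\ell$. Hence the probability that $\|P\|\ge2^{-\ell_1}$ and $\xi$ lies in this set is $O(\e)$. We conclude that
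\begin{equation}\label{steep}
\PP\big(|P'(\xi)|>2^{-j_0/2}\big)\ge c_*/(4J).
\end{equation}

Now condition on $(\mathbf q,[\xi]_{j_0})$. For each value of this pair, consider the three nonnegative quantities
$$\MI(X;\tau),\qquad\MI(X;\tilde\tau),\qquad\log(C_*M(\ell-j_0))-H(\xi),$$
computed under the conditional law. By \eqref{double} and the bound $H([\xi]_{j_0})\le\gamma j_0+o(\ell)$, their averages are $O(\e\ell)$. By Markov's inequality, there is a value that is compatible with the event in \eqref{steep} and for which all three are $O(\e\ell)$. We work under this conditional law from now on.

The polynomial $P$ is now fixed and $|P''|\lesssim1$. So on the interval of length $2^{-j_0}$ containing $\xi$ we have $|P'|\sim2^{-j_2}$, for some integer $0\le j_2\le j_0$. It follows that the values of $Z$ form a thin set, with a larger constant in place of $C_*$. They lie in an interval of length $O(2^{-j_1})$, where $j_1=j_0+j_2\le\sigma\ell/4$. Also $H(\xi\mid Z)\le\gamma j_2+o(\ell)$. Therefore
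$$H(Z\mid[Z]_{j_1})\ge\gamma(\ell-j_1)-O(\e\ell).$$
As $Z$ is now a function of $X$, Lemma \ref{sum} applies with $\sigma/4$ in place of $\sigma$. It gives $H(\tilde\tau)\ge(1-\sigma/2)\ell$. Thus $H(U\mid X)=H(\tilde\tau\mid X)\ge(1-\sigma)\ell$ for small $\e$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}

We prove Proposition \ref{spread} in the first three subsections. Let $R=(w,v)$ be uniformly distributed on $\Omega$. For $0\le a\le N$, let $R_a=(w^a,v^a)$ be the rectangle of level $n+a$ containing $R$. Let $X_a$ be the pair of words obtained from $(w,v)$ by removing the prefixes $w^a$ and $v^a$. Counting words gives $H(R_a)\le2a+O(1)$ and $H(X_a)\le2(N-a)+O(1)$.

We put $c_0=\gamma/20$ and $k=\lfloor c_1N\rfloor$, where $c_1\in(0,c_0)$ is a small constant fixed below. We then fix an integer $J\ge\max\{J_0,3/c_1\}$. These constants depend only on the two systems. Afterwards we take $\beta$ small in terms of $\sigma$, and $\e=\beta^2$.

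\subsection{Estimating the entropy of the jets}

Let $a$ run through the numbers $\lceil c_0N\rceil+ik$, $i\ge0$, which do not exceed $(1-c_0)N$. For the first of them $H(X_a)\ge(\gamma-\e-2c_0)N-O(1)$, and for the last $H(X_a)\le4c_0N+O(1)$. The difference is at least $\gamma N/2$. So we can fix $a\in[c_0N+k,(1-c_0)N]$ such that
\begin{equation}\label{past}
H(X_{a-k}\mid X_a)\ge H(X_{a-k})-H(X_a)\ge\gamma k/2.
\end{equation}
We write
$$L=N-a,\qquad X=X_a=(\bar w,\bar v),\qquad(x,y)=(g_{\bar w}(x_*),h_{\bar v}(y_*)).$$
Let $f$ be the function whose graph is the curve $F_{R_a}=T_{R_a}(t)$. It is determined by $R_a$. It is holomorphic and bounded on a disc of fixed radius about $x$, and
$$|f'(x)|\sim1,\qquad f(x)=y+O(2^{-L}).$$
For integers $b$ we define
$$D_b=\big([f^{(j)}(x)]_{L-jb}\big)_{1\le j\le J},\qquad Y=[f(x)]_{L+\ell}.$$
Thus $D_b$ describes the curve with precision $2^{-L}$ on an interval of length $2^{-b}$. Note that $D_{b-1}$ determines $D_b$, and $H(D_{b-1}\mid D_b)\le J^2$.

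The derivatives of $f$ at $x$ differ by $O(2^{-L})$ from those of the level curve of $F_{R_a}$ through $(x,y)$. So $(X,D_k)$ determines the first $J_0$ derivatives of that level curve up to $O(2^{J_0k-L})$. Passing from $R_{a-k}$ to $R_a$ adds $O(k)$ letters to each word. Since $a,L\ge c_0N$, Proposition \ref{sep} shows that $(X,D_k)$ determines that many final letters of $w^a$ and $v^a$, provided $c_1$ is small. To know $X_{a-k}$ it remains to specify two lengths. By \eqref{past},
\begin{equation}\label{cross}
H(D_k\mid X)\ge\gamma k/2-O(\log N).
\end{equation}
This is the only use of non-resonance in the proof of Proposition \ref{spread}.

Put $\ell'=\lfloor\sigma\ell/(200J)\rfloor$, and let $b$ range over $[k,L-4\ell]$. We have $H(D_{L-5\ell})=O(\ell)$ and $H(Y\mid X)\le\ell+O(1)$. For small $\beta$, telescoping and \eqref{cross} give
$$\sum_bH(D_{b-\ell'}\mid D_b,X)\ge\gamma k\ell'/4,\qquad\sum_b\MI(Y;D_{b-\ell}\mid D_b,X)\le\ell(\ell+O(1)).$$
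Each term of the first sum is at most $J^2\ell'$. So at least $c_2N$ of its terms are at least $c_2\ell'$, where $c_2>0$ depends only on the systems. Among them we can fix $b$ such that
\begin{equation}\label{goodb}
H(D_{b-\ell'}\mid D_b,X)\ge c_2\ell',\qquad\MI(Y;D_{b-\ell}\mid D_b,X)\lesssim\beta\ell.
\end{equation}

\subsection{Passing to a tube}

Let $x_b=[x]_b$ and $\xi_0=2^b(x-x_b)$, and define
$$p(u)=\sum_{j=0}^J\frac{f^{(j)}(x_b)}{j!}(2^{-b}u)^j.$$
Since $Jb\ge2N$, Taylor's formula gives
\begin{equation}\label{taylor}
p^{(j)}(\xi_0)=2^{-jb}f^{(j)}(x)+O(2^{-2N}),\qquad0\le j\le J.
\end{equation}
We call $\mc T=(x_b,[p]_L)$ the \emph{tube}. We describe the curve and the point inside the tube by
$$\tau+q=2^L\big([p]_{L+\ell}-[p]_L\big),\quad q(0)=0,\qquad\xi=[\xi_0]_\ell,\qquad U=\tau+[q(\xi)]_\ell.$$
Then
\begin{equation}\label{fU}
f(x)=[p]_L(\xi_0)+2^{-L}\big(U+O(2^{-\ell})\big).
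\end{equation}

The coefficients of $p$ and its derivatives at $\xi_0$ are related by a triangular matrix which is bounded and has bounded inverse. Together with \eqref{taylor}, \eqref{fU} and $f(x)=y+O(2^{-L})$, this gives the following, with $\ell_1=J\ell'$.
\begin{itemize}
\item Given $X$, the variables $\mc T$ and $D_b$ nearly determine each other.
\item Given $(X,\mc T)$, the variables $U$ and $Y$ nearly determine each other.
\item Given $(X,\mc T)$, the variable $D_{b-\ell}$ nearly determines $q$, and $[q]_{\ell_1}$ nearly determines $D_{b-\ell'}$.
\end{itemize}
So \eqref{goodb} implies
\begin{equation}\label{hyp1}
H([q]_{\ell_1}\mid\mc T)\ge c_2\ell_1/J-O(1),\qquad\MI(U;q\mid X,\mc T)\lesssim\beta\ell.
\end{equation}

We next show that, inside the tube, the point is almost independent of the curve. This is because $\Omega$ is nearly as large as possible.

All points $(x,y)$ belonging to a given tube lie within $O(2^{-L})$ of any one of its curves. A square of side $2^{-L}$ containing $(x,y)$ nearly determines $X$. By Lemma \ref{count}, the values of $\xi$ in a given tube form a thin set, with $C_*$ depending only on the systems, and
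\begin{equation}\label{upper}
H(X\mid\mc T)\le\gamma(L-b)+o(N),\qquad H(X\mid\mc T,\xi)\le\gamma(L-b-\ell)+o(N).
\end{equation}
On the other hand, $(\mc T,\tau,q)$ is a function of $(R_a,x_b)$. This pair takes $O(M(a)M(b))$ values, while $(R_a,X)$ determines $R$. Hence
\begin{equation}\label{lower}
H(X\mid\mc T,\tau,q)\ge\log|\Omega|-H(R_a,x_b)\ge\gamma(L-b)-\e N-o(N).
\end{equation}
Since $\e N=\beta^2N\sim\beta\ell$, comparing \eqref{upper} with \eqref{lower} gives
\begin{equation}\label{hyp2}
\MI(X;\tau,q\mid\mc T)\lesssim\beta\ell,\qquad\log(C_*M(\ell))-H(\xi\mid\mc T)\lesssim\beta\ell.
\end{equation}

\subsection{Concluding the proof of Proposition \ref{spread}}

The entropy of $[q]_{\ell_1}$ never exceeds $J\ell_1$. By \eqref{hyp1}, the tubes in which it is at least $c_2\ell_1/(2J)$ have total probability $\gtrsim1$. The other three quantities in \eqref{hyp1} and \eqref{hyp2} are averages over the tubes of nonnegative numbers. By Markov's inequality, in one of these tubes all three numbers are $O(\beta\ell)$.

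The implied constant does not depend on $\beta$. So for small $\beta$, Lemma \ref{shear} applies in this tube, with $\sigma/2$ in place of $\sigma$. We obtain a value of $(\mc T,X)$ given which $U$ takes at least $2^{(1-\sigma/2)\ell}$ values. Let $\Omega'$ consist of the rectangles with this value.

We have $g_{w^a}+h_{v^a}\circ f=t$. By the chain rule and \eqref{dist},
$$s_R=-f'(x)\frac{g_{\bar w}'(x_*)}{h_{\bar v}'(y_*)}+O(2^{-L}),\qquad T_R(t)=\frac{f(x)-y}{h_{\bar v}'(y_*)}+O(2^{-L}),$$
and $A_w,B_v$ are within $O(2^{-L})$ of $A_{\bar w},B_{\bar v}$ in $C^1$. On $\Omega'$, the number $f'(x)$ varies by $O(2^{b-L})=O(2^{-4\ell})$. So the shapes differ by at most $2^{-3\ell}$. Finally $|h_{\bar v}'(y_*)|\sim2^{-L}$, so \eqref{fU} shows that $[T_R(t)]_\ell$ takes $\gtrsim2^{(1-\sigma/2)\ell}$ values on $\Omega'$. This proves Proposition \ref{spread}.

\subsection{Proof of part (a)}

It suffices to show that
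\begin{equation}\label{gamma}
\gamma=\max\{0,d-1\}.
\end{equation}
Suppose $\gamma$ is larger. Choose $\sigma\in(0,1)$ with $2\sigma<\gamma+1-d$, and take $\beta,\e,N,\ell$ as in Proposition \ref{spread}. There are $t$ and a rectangle, of some level $n$, containing at least $2^{\gamma(N+\ell)}$ rectangles of level $n+N+\ell$ crossed by $t$.

Group them according to the rectangles of level $n+N$ that contain them. There are at most $2^{\gamma N+o(N)}$ groups, each with at most $2^{\gamma\ell+o(N)}$ members. So the family $\Omega$ of rectangles of level $n+N$ whose group has at least $2^{(\gamma-\sigma)\ell}$ members satisfies $|\Omega|\ge2^{\gamma N-o(N)}$.

Take $\Omega'$ from Proposition \ref{spread}, and let $F$ be the shape of one of its members. For each $R\in\Omega'$, the part of $K_1\times K_2$ in the strip $|F-T_R(t)|\lesssim2^{-\ell}$ meets $\gtrsim2^{(\gamma-\sigma)\ell}$ dyadic squares of side $2^{-\ell}$. Choose one strip for each value of $[T_R(t)]_\ell$. Each square meets $O(1)$ of the chosen strips, so
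$$2^{(1-\sigma)\ell}\,2^{(\gamma-\sigma)\ell}\lesssim2^{d\ell}.$$
This is false for large $N$, and \eqref{gamma} follows.

\subsection{Proof of part (b)}

Now $\gamma=d-1>0$. Take $\kappa$ from Proposition \ref{L1}, and take $\beta,\e$ from Proposition \ref{spread} with $\sigma=\kappa/4$. Any large $j$ can be written as $j=N+\ell+O(1)$ with $\ell=\lfloor\beta N\rfloor$. Splitting $\nu=\mu_1*\mu_2$ according to the rectangles of level $N$, we get
\begin{equation}\label{split}
|\nu*\psi_{2^{-j}}(t)|\lesssim2^{-\gamma N}\sum_{R:\,|T_R(t)|\le C_0}E_R(T_R(t)),\qquad E_R(T)=\sup_{r\sim2^{-\ell}}|\nu_R*\psi_r(T)|.
\end{equation}
The range of $r$ is the same for all $R$, and the sum has at most $2^{\gamma N+o(N)}$ terms.

We need three properties of $E_R$. First, Lemma \ref{count} gives
\begin{equation}\label{E1}
E_R\lesssim2^\ell M(\ell)2^{-d\ell}=2^{o(N)}.
\end{equation}
Second, $\psi_r$ has Lipschitz constant $O(2^{2\ell})$, and the weight defining $\nu_R$ depends in a Lipschitz way on $\nabla F_R$. Therefore
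\begin{equation}\label{E2}
|E_R-E_{R'}|\lesssim2^{-\ell}\qquad\text{if }\|F_R-F_{R'}\|_{C^1}\le2^{-3\ell}.
\end{equation}
Third, let $\Delta$ be a dyadic interval of length $2^{-\ell}$, and let $\Delta^*$ be its dilate by a large constant. Since $\int\psi=0$,
$$\sup_\Delta E_R\lesssim2^{2\ell}\iint_{\Delta^*\times\Delta^*}|p_R(u)-p_R(u')|\,du\,du'.$$
Summing over $\Delta$ and using Proposition \ref{L1}, we obtain
\begin{equation}\label{E3}
\sum_\Delta\sup_\Delta E_R\lesssim2^{(1-\kappa)\ell}.
\end{equation}

Let $\Omega$ consist of the rectangles in \eqref{split} with $E_R(T_R(t))>2^{-\kappa\ell/2}$. Suppose $|\Omega|\ge2^{(\gamma-\e)N}$. By Proposition \ref{spread} and \eqref{E2}, a single function $E_R$ then exceeds $2^{-\kappa\ell/2-1}$ somewhere in each of at least $2^{(1-\kappa/4)\ell}$ intervals $\Delta$. This contradicts \eqref{E3}.

So $|\Omega|<2^{(\gamma-\e)N}$. Using \eqref{E1} for the terms in $\Omega$, we conclude that
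$$\|\nu*\psi_{2^{-j}}\|_{L^\infty}\le2^{o(N)}\big(2^{-\kappa\ell/2}+2^{-\e N}\big)\lesssim2^{-\alpha j}$$
for some $\alpha>0$. The derivative of $\nu*\psi_{2^{-j}}$ is $O(2^{2j})$, so the series \eqref{LP} converges in a H\"older space. The set where the density is positive is open, and it is dense in the support $K_1+K_2$ of $\nu$. This proves Theorem \ref{main}.

\section{Some Examples}\label{examples}

\subsection{Quadratic Julia sets}

Let $c<-2$ and $f_c(z)=z^2+c$, and let $\zeta<|c|$ be the positive fixed point of $f_c$. The branches $g_\pm(z)=\pm\sqrt{z-c}$ on $[-\zeta,\zeta]$ form a system of our type, with attractor $\mc J_c$. The points $e_j=f_c^j(0)$ satisfy
$$e_1=c,\qquad|c|<e_2<e_3<\cdots,\qquad e_j\to\infty.$$
So the set $\mc E=\{e_j:j\ge1\}$ is discrete and disjoint from $-\mc E$. We need three facts.

(i) \emph{The map $A_\theta^{-1}$ extends to an entire function.} Indeed, if $\theta=\theta'w$, then $A_\theta^{-1}=f_c^{|w|}\circ A_{\theta'}^{-1}\circ\Lambda$, where $\Lambda$ is affine with ratio $\sim r_w$ and $\Lambda(0)\in A_{\theta'}(\mc J_c)$. By \eqref{dist}, this formula is valid on a disc of radius $\gtrsim r_w^{-1}$.

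(ii) \emph{The map $A_\theta$ continues along every path in $\C\setminus\mc E$, with nonvanishing derivative.} The inverse branches of the iterates of $f_c$ are univalent on every disc that avoids $\mc E$. Along a chain of such discs, Koebe's distortion theorem gives locally uniform upper and lower bounds on $|A_w'|$. The continuations of $A_{\theta_n\cdots\theta_1}$ then converge by Vitali's theorem.

(iii) \emph{The largest real interval to which $A_\theta$ extends analytically is $(c,e)$, where $e_2\le e\le\infty$, and $e=e_2$ exactly when $\theta_1=-$.} To see this, write $\theta=\theta'\theta_1$. On $(c,e_2)$, the map $A_\theta$ is an affine function of $A_{\theta'}\circ g_{\theta_1}$. Since $A_{\theta'}'(0)\ne0$, the derivative of $A_\theta$ blows up at $c$. The behavior at $e_2$ follows from $g_-(e_2)=c$ and $g_+(e_2)=|c|<e_2$.

By (iii) and induction, $A_\theta$ determines $\theta$, even if it is known only up to an affine map.

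\begin{proposition}\label{quad}
Take the systems for $c$ and $c'$, both less than $-2$. If a germ is straight for two different pairs $(\theta,\eta)$ and $(\tilde\theta,\tilde\eta)$, then $c=c'$. Moreover, $\theta$ and $\eta$ become equal after finitely many final letters are deleted from each.
\end{proposition}

\begin{proof}
If $\theta=\tilde\theta$, then $B_\eta=B_{\tilde\eta}$ and so $\eta=\tilde\eta$. The converse holds too. Thus $\theta\ne\tilde\theta$ and $\eta\ne\tilde\eta$.

Delete common final letters, changing the germ as in Proposition \ref{sep}, until the last letters differ in both pairs. Then delete one more letter from all four words. Since $g_-=-g_+$ and $h_-=-h_+$, we obtain words $\theta^1,\theta^2,\eta^1,\eta^2$, a germ $\phi$, and affine maps $\Lambda_1,\Lambda_2$ such that
\begin{equation}\label{two}
\phi(z)=B_{\eta^1}^{-1}\big(\Lambda_1A_{\theta^1}(z)\big)=-B_{\eta^2}^{-1}\big(\Lambda_2A_{\theta^2}(-z)\big).
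\end{equation}
Here $\theta^1$ and $\eta^1$ come from $\theta$ and $\eta$.

By (i) and (ii), both formulas continue along every path avoiding $\mc E\cup(-\mc E)$. The first shows that every branch is regular at the points of $-\mc E$, and the second shows that every branch is regular at the points of $\mc E$. Hence $\phi$ is entire. By symmetry so is $\phi^{-1}$, and therefore $\phi$ is affine.

By \eqref{two}, $\phi$ maps the interval of $A_{\theta^1}$ given by (iii) onto that of $B_{\eta^1}$. It also maps the reflected interval of $A_{\theta^2}$ onto the reflected interval of $B_{\eta^2}$. Taking intersections, we see that $\phi$ maps $(c,-c)$ onto $(c',-c')$. The intervals in (iii) extend farther to the right than to the left, so $\phi(z)=sz$ with $s=c'/c$.

Deleting one further letter from $\theta^1$ and $\eta^1$ turns $\phi$ into $u\mapsto\pm\sqrt s\,u$. This map also sends one interval from (iii) onto another. So the sign is positive and $\sqrt s\,c=c'$. Thus $s=1$ and $c=c'$, and \eqref{two} gives $\theta^1=\eta^1$.
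\end{proof}

\begin{proof}[Proof of Corollary \ref{julia}]
If $c\ne c'$, the systems are not resonant, and Theorem \ref{main} applies to $\mc J_c$ and $s\mc J_{c'}$.

Suppose $c=c'$. Let $K_1$ be generated by the maps $g_u\circ g_+$ with $|u|=m$, and $K_2$ by the maps $g_u\circ g_-^{m+1}$ with $|u|=m^2$. For $a<\delta(c)$, the sum $\sum_{|u|=n}r_u^a$ grows exponentially in $n$. So the dimensions of $K_1$ and $K_2$ tend to $\delta(c)$, and their sum exceeds $1$ for large $m$.

An infinite word of the first system contains no run of $m+1$ minus signs, while an infinite word of the second contains infinitely many. By Proposition \ref{quad} the two systems are not resonant. So $g_w(K_1)+sg_v(K_2)$ contains an interval for all words $w,v$. These intervals lie in $\mc J_c+s\mc J_c$ and come arbitrarily close to each of its points.
\end{proof}

\subsection{Typical pairs}

Take any two systems whose maps send $I_1$ and $I_2$ into their interiors. We perturb them by adding a small polynomial of degree at most $m$ to each map.

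\begin{proposition}\label{codim}
For every $D$ there are $m$ and a neighborhood $\mc U$ of $0$ in the space of these perturbations, such that the resonant parameters in $\mc U$ have Hausdorff dimension at most $\dim\mc U-D$.
\end{proposition}

\begin{proof}
By symmetry, and after deleting common letters, it suffices to treat resonances with $\theta_1\ne\tilde\theta_1$. Normalize $A_\theta$ and $A_{\tilde\theta}$ affinely to have value $0$ and derivative $1$ at $x$. Let $\Theta_j(\theta,\tilde\theta,x)$ be the $j$th derivative of $A_{\tilde\theta}\circ A_\theta^{-1}$ at $0$, and define $\Xi_j$ likewise for the second system. A resonance with $y=\phi(x)$ and $s=\phi'(x)$ gives
\begin{equation}\label{res}
\Theta_j(\theta,\tilde\theta,x)=s^{j-1}\Xi_j(\eta,\tilde\eta,y)\qquad\text{for all }j\ge2.
\end{equation}
Both sides are analytic in the parameter, locally uniformly in the other variables.

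Perturb only $g_{\theta_1}$, in the direction $P$. This does not change the right side of \eqref{res}. With $x_i=g_{\theta_i\cdots\theta_1}(x)$, viewed as a function of $x$, we have
$$\frac{A_\theta''}{A_\theta'}(x)=\sum_{i\ge0}\frac{g''_{\theta_{i+1}}}{g'_{\theta_{i+1}}}(x_i)\,x_i'.$$
So, up to $O_j(\|P\|_{C^{j-1}})$, the first variation of $\Theta_j$ is a sum of terms
$$\pm P^{(j)}(x_i)(x_i')^{j-1}/g_{\theta_1}'(x_i).$$
There is one term for each occurrence of the letter $\theta_1$ in $\theta$, and an analogous one for each occurrence in $\tilde\theta$. Exactly one term has $i=0$.

Let $P^{(j)}$ be a bump of height $1$ at $x$ whose support shrinks to $x$, with $\|P\|_{C^{j-1}}\to0$. In the limit only the terms with $x_i=x$ survive, and for them $|x_i'|\le\lambda^i$. Hence the limiting variation of $\Theta_j$ is nonzero for all $j\ge j_0$, where $j_0$ depends only on $\lambda$. The variations of $\Theta_{j'}$ with $j'<j$ tend to zero. It follows that the differentials of $\Theta_{j_0},\dots,\Theta_{j_1}$ are linearly independent, for every $j_1$.

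Polynomials are dense in $C^{j_1}$, and the set of triples $(\theta,\tilde\theta,x)$ with $\theta_1\ne\tilde\theta_1$ and $x\in I_1$ is compact. So for suitable $m$ and $\mc U$, the equations \eqref{res} with $j_0\le j\le j_1$ define a uniform family of submersions on $\mc U$.

Restrict $s$ to a bounded interval. By \eqref{dist}, the set of all $(\theta,\tilde\theta,\eta,\tilde\eta,x,y,s)$ can be divided into $O(r^{-D_0})$ pieces on which these equations vary by $O(r)$. The exponent $D_0$ does not depend on $j_1$. The resonant parameters from one piece are covered by $O(r^{-\dim\mc U+j_1-j_0+1})$ balls of radius $r$. Taking $j_1\ge j_0+D_0+D$, and then a countable union over intervals of $s$, proves the proposition.
\end{proof}

\end{document}
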